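\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{The Mizohata--Takeuchi conjecture for semialgebraic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Mizohata--Takeuchi conjecture, with no loss, for indicator functions of semialgebraic sets of bounded complexity and uniformly convex $C^2$ hypersurfaces in every dimension. The main tool is a bilinear version of the stationary set estimate of Basu, Guo, Zhang and Zorin-Kranich. It also yields Stein's conjecture, up to one logarithm, for all semialgebraic weights.
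\end{abstract}

\maketitle

\section{Statement of the main results}

The main result bounds the mass of a Fourier extension on a set of bounded complexity by the largest intersection of that set with a line.

\begin{thm}\label{thm:main}
Let $n\ge2$. Let $\Sigma$ be a compact subset of a $C^2$ hypersurface in $\R^n$ with definite second fundamental form, and let $\sigma$ be surface measure on $\Sigma$. If $U\subset\R^n$ is semialgebraic of complexity at most $k$, then for all $f\in L^2(\sigma)$,
\[
\int_U|\widehat{f\,d\sigma}|^2\lesssim_{\Sigma,k}\Big(\sup_{\text{lines }\ell}\cH^1(U\cap\ell)\Big)\|f\|_{L^2(\sigma)}^2 .
\]
\end{thm}

A set has \emph{complexity at most $k$} if it is a Boolean combination of sign conditions on at most $k$ polynomials of degree at most $k$. The complexity of a function is that of its graph. The case $n=2$ is a recent theorem of Hao, Wang and Zhang \cite{HWZ}. For $n\ge3$ we know of no earlier proof, even with a loss of $R^\varepsilon$ on balls of radius $R$.

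Theorem \ref{thm:main} follows from a scale invariant statement. Write $n=d+1$ and $z=(x,t)\in\R^d\times\R$. Let $\gamma\in C^2(\R^d)$ satisfy
\begin{equation}\label{eq:convex}
\Lambda^{-1}I\le\nabla^2\gamma\le\Lambda I,
\end{equation}
and put
\[
\Gamma(\xi)=(\xi,\gamma(\xi)),\qquad Ef(z)=\int_{\R^d}e^{iz\cdot\Gamma(\xi)}f(\xi)\,d\xi .
\]
From now on implicit constants depend only on $d$, $k$ and $\Lambda$.

\begin{thm}\label{thm:global}
Let $U\subset\R^{d+1}$ be semialgebraic of complexity at most $k$, and let
\[
L(U)=\sup_{x_0,v\in\R^d}\big|\{t\in\R:(x_0+tv,t)\in U\}\big| .
\]
Then $\int_U|Ef|^2\lesssim L(U)\|f\|_2^2$ for all $f\in L^2(\R^d)$.
\end{thm}

\subsection{A bilinear stationary set estimate}

Let $\theta\subset\R^d$ be a cube with center $\xi_\theta$ and side $1/s$. A \emph{$\theta$-tube} is a translate of
\[
\{(x,t):|x+t\nabla\gamma(\xi_\theta)|\le s,\ |t|\le s^2\}.
\]
For $\xi,\eta$ in the concentric cube $8\theta$, the phase $z\cdot(\Gamma(\xi)-\Gamma(\eta))$ varies by $O(1)$ on such a tube. These tubes are the stationary sets of our problem. For a function $w$ on $\R^n$, define
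\[
K_\theta(w)=\sup_{\theta\text{-tubes }T}s^{-d}\int_T|w|,
\qquad
N_\theta(w)=\sup\Big\{\int|w|\,|Ef|^2:\supp f\subset\theta,\ \|f\|_2\le1\Big\}.
\]

\begin{thm}[Bilinear stationary set estimate]\label{thm:bilinear}
Let $w:\R^n\to\R$ be bounded, compactly supported and semialgebraic of complexity at most $k$. Let $\theta_1,\theta_2$ be cubes of side $1/s$ with $\theta_2\subset8\theta_1$ and $\dist(\theta_1,\theta_2)\ge1/s$. If $f_i$ is supported in $\theta_i$, then
\[
\Big|\int w\,Ef_1\,\overline{Ef_2}\Big|\lesssim K_{\theta_1}(w)\,\|f_1\|_2\|f_2\|_2 .
\]
\end{thm}

Thus the integral is controlled by the mass of $w$ on one tube, however large the support of $w$ may be.

\subsection{Comparison to earlier work}

The conjecture of Mizohata and Takeuchi \cite{Mi,Ta} asserts that
\[
\int w\,|\widehat{f\,d\sigma}|^2\lesssim\Big(\sup_\ell\int_\ell w\Big)\|f\|_{L^2(\sigma)}^2
\]
for every weight $w\ge0$. It arose in the study of first order perturbations of the Schr\"odinger equation. In the stronger conjecture that goes back to Stein \cite{St}, each frequency is charged only for the lines normal to $\Sigma$ at that frequency.

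For the sphere, positive results are known for radial weights \cite{BRV,CS} and for weights carried by circles in the plane \cite{BCSV}. For general weights on a ball of radius $R$, Carbery, Iliopoulou and Wang \cite{CIW} proved the inequality with a loss of $R^{\frac{n-1}{n+1}+\varepsilon}$. Cairo \cite{Ca} showed that the inequality without loss fails for every hypersurface that does not lie in a hyperplane. Cairo and Zhang \cite{CZ} then showed that the power $\frac{n-1}{n+1}$ is needed for some convex $C^2$ hypersurfaces. What remains is to find the classes of weights for which the conjectures hold.

The closest work is \cite{HWZ}, which proves Theorem \ref{thm:global} for $d=1$ and $f$ supported in $[-1,1]$. Its starting point is the stationary set estimate of Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}. That estimate bounds the kernel $\widehat{\one_U}(\Gamma(\eta)-\Gamma(\xi))$ by $|\xi-\eta|^{-1}\sup_\ell\cH^1(U\cap\ell)$, and Schur's test gives the result up to a logarithm. The logarithm is removed in \cite{HWZ} with methods of Ricci and Stein \cite{RS}. For $d\ge2$ there is no comparable pointwise bound. If $U$ is a cube of side $R$ with a face perpendicular to $\Gamma(\eta)-\Gamma(\xi)$, the kernel can have size $R^d$ when $|\xi-\eta|\sim1$. Theorem \ref{thm:bilinear} replaces the pointwise bound by an operator bound.

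\subsection{Applications}

The first application concerns semialgebraic weights that need not be indicator functions. Put
\[
X^*w(\xi)=\sup_{x_0\in\R^d}\int_\R w(x_0-t\nabla\gamma(\xi),t)\,dt .
\]

\begin{cor}\label{cor:stein}
Let $R\ge2$ and $Q=[0,1)^d$. Let $w\ge0$ be semialgebraic of complexity at most $k$ and vanish for $|t|>R$. For $f$ supported in $Q$,
\begin{equation}\label{eq:stein}
\int w\,|Ef|^2\lesssim\log R\int_Q|f(\xi)|^2X^*w(\xi)\,d\xi .
\end{equation}
Moreover, with suprema taken over dyadic cubes $\theta\subset Q$,
\begin{equation}\label{eq:knapp}
\sup_\theta K_\theta(w)\lesssim N_Q(w)\lesssim\log R\,\sup_\theta K_\theta(w).
\end{equation}
\end{cor}

Inequality \eqref{eq:stein} is Stein's conjecture for these weights, up to one logarithm. By \eqref{eq:knapp}, single wave packets determine the best weighted constant to the same accuracy. The second application is a smoothing estimate.

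\begin{cor}\label{cor:smoothing}
If $n\ge2$ and $U\subset\R^n$ is semialgebraic of complexity at most $k$, then
\[
\int_\R\int_U\big||D|^{1/2}e^{it\Delta}f(y)\big|^2\,dy\,dt\lesssim_{n,k}\Big(\sup_\ell\cH^1(U\cap\ell)\Big)\|f\|_{L^2(\R^n)}^2 .
\]
\end{cor}

\subsection{A few remarks on the proofs}

The key idea comes from \cite{BGZZ}. Parametric integrals of semialgebraic functions are definable in an o-minimal structure. They therefore change monotonicity a bounded number of times, and their variation is controlled by their supremum. We apply this to averages of $w$, in the form that a level set has a bounded number of sheets. The sheets that matter are nearly perpendicular to a chord of the hypersurface. By convexity both waves cross them transversally, so each sheet carries a bounded flux.

Summing Theorem \ref{thm:bilinear} over scales costs a logarithm. For indicator functions we avoid it by sorting the points of $U$ by their distance to the boundary, and by stopping the sum at a scale adapted to that distance. The last step uses an observation made for planar regions in \cite{HWZ}: a region without long segments must bend, and bounded complexity limits the total bending.

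We do not know whether the logarithm in \eqref{eq:stein} can be removed, or whether Theorem \ref{thm:main} holds for saddle-shaped hypersurfaces. The proof gives no explicit dependence on $k$.

\section{Bounding bilinear forms by the mass of tubes}

This section proves Theorem \ref{thm:bilinear}.

\subsection{Tools from o-minimal geometry}

\emph{Definable} will mean definable in the structure $\R_{\mathrm{an},\exp}$, which is o-minimal \cite{DMM}. A definable family is the collection of fibers of a definable set. We use three known results.

\begin{itemize}
\item[(T1)] Semialgebraic sets of complexity at most $k$ form finitely many semialgebraic families. First order constructions preserve semialgebraic families and definable families. For a definable family of functions of one variable there is a number $m$ such that the domain of each member splits into at most $m$ points and open intervals, with the function continuous and monotone on each interval. See \cite[Chapters 2 and 3]{vdD}.
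\item[(T2)] Let $F$ be semialgebraic on $Y\times\R^m$, with $F(y,\cdot)$ integrable for every $y\in Y$. Then $y\mapsto\int F(y,u)\,du$ is definable. See \cite{CLR} and \cite[Theorem 1.3]{CM}.
\item[(T3)] There is a constant $C_n$ with the following property. Every definable family $(S_y)$ of subsets of $\R^n$ splits into finitely many definable families $(S_y^i)$ such that each nonempty $S^i_y$ is a cell of slope $C_n$, in orthonormal coordinates depending only on $i$. See Kurdyka and Parusi\'nski \cite[Proposition 1.4]{KP}.
\end{itemize}

Cells of slope $C$ are defined inductively, starting from the point $\R^0$. A cell in $\R^m$ has the form $\{y_m=g(y')\}$ or $\{g_1(y')<y_m<g_2(y')\}$, where $y'$ ranges over a cell of slope $C$ in $\R^{m-1}$. The functions are $C^1$ with differentials of norm at most $C$, and $g_1\equiv-\infty$ or $g_2\equiv+\infty$ is allowed.

\begin{lem}\label{lem:paths}
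There is $M=M(n)$ such that any two points $p,q$ of a cell $S_y^i$ in \textup{(T3)} are joined inside that cell by a piecewise $C^1$ path of length at most $M|p-q|$. These paths form a definable family with parameters $y,p,q$.
\end{lem}

\begin{proof}
We induct on the dimension. Let $c$ join the projections $p',q'$ in the base cell, with length at most $M'|p'-q'|$. If the cell is a graph, lift $c$ to the graph. Otherwise lift $c$ to the graph of $(1-\lambda)g_1+\lambda g_2$, with $\lambda\in(0,1)$ chosen so that this graph contains $p$. If one of $g_1,g_2$ is infinite, use a vertical translate of the other, and if both are infinite, use a constant. Then continue to $q$ along a vertical segment. The total length is at most $(1+2(1+C_n)M')|p-q|$. Every step of the construction is definable.
\end{proof}

\subsection{Rescaling and Whitney pairs}

Let $\widehat w(\zeta)=\int w(z)e^{-iz\cdot\zeta}dz$. For $w\in L^1$ and compactly supported $f_1,f_2\in L^2$, write
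\begin{equation}\label{eq:B}
B_w(f_1,f_2)=\int w\,Ef_1\overline{Ef_2}
=\iint\widehat w\big(\Gamma(\eta)-\Gamma(\xi)\big)f_1(\xi)\overline{f_2(\eta)}\,d\xi\,d\eta .
\end{equation}
The quantity $N_\theta(w)$ is subadditive and monotone in $|w|$. It is also translation invariant, since translating $Ef$ amounts to modulating $f$. Together with Plancherel's theorem this gives
\begin{equation}\label{eq:N}
N_\theta(\nu*w)\le\|\nu\|_1N_\theta(w),\qquad
N_\theta(w)\le(2\pi)^d\int\|w(\cdot,t)\|_\infty\,dt .
\end{equation}
If $f_i$ is supported in $\theta_i$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
|B_w(f_1,f_2)|\le N_{\theta_1}(w)^{1/2}N_{\theta_2}(w)^{1/2}\|f_1\|_2\|f_2\|_2 .
\end{equation}

Call $\gamma$ \emph{normalized} if $\gamma(0)=0$ and $\nabla\gamma(0)=0$. \emph{Rescaling by $s$ at $\xi_0$} means the substitution
\[
\xi=\xi_0+\tilde\xi/s,\qquad \tilde x=(x+t\nabla\gamma(\xi_0))/s,\qquad \tilde t=t/s^2 .
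\]
It replaces $\gamma$ by the normalized function
$s^2\big(\gamma(\xi)-\gamma(\xi_0)-\nabla\gamma(\xi_0)\cdot(\xi-\xi_0)\big)$ of $\tilde\xi$, which again satisfies \eqref{eq:convex}. With $\tilde w(\tilde z)=w(z)$ and $\tilde f(\tilde\xi)=s^{-d/2}f(\xi)$, complexity and $L^2$ norms are unchanged. The quantities $B_w$, $N_\theta$, $K_\theta$ and $L$ equal $s^2$ times their rescaled counterparts.

For normalized $\gamma$, the differences $\Gamma(\eta)-\Gamma(\xi)$ with $\xi,\eta\in[-4,4]^d$ lie in a ball $B(0,R_0)$, where $R_0=R_0(d,\Lambda)\ge1$. Fix
\[
\phi(z)=c\big((4R_0)^{-2}-|z|^2\big)_+,\qquad\int\phi=1 .
\]
Then $\widehat\phi\ge1/2$ on $B(0,2R_0)$, so there is a Schwartz function $\mu$ with $\widehat\mu\,\widehat\phi=1$ on $B(0,R_0)$. For normalized $\gamma$, for $f_1,f_2$ supported in $[-4,4]^d$ and for $\theta\subset[-4,4]^d$, formulas \eqref{eq:B} and \eqref{eq:N} give
\begin{equation}\label{eq:mollify}
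B_w(f_1,f_2)=B_{\mu*\phi*w}(f_1,f_2),\qquad N_\theta(w)\lesssim N_\theta(\phi*|w|).
\end{equation}

Let $\cD_s$ be the set of half-open dyadic cubes of side $1/s$, and let $f_\theta=f\one_\theta$. Two cubes in $\cD_s$ are \emph{adjacent} if their closures meet. As in \cite{TVV}, write $\theta\sim\theta'$ if they are not adjacent but their parents are. Then $\theta'\subset8\theta$ and $\dist(\theta,\theta')\ge1/s$, and each $\theta$ has $O(1)$ partners. The products $\theta\times\theta'$ with $\theta\sim\theta'$, over all dyadic $s$, partition the complement of the diagonal.

\subsection{Traces on Lipschitz graphs}

The next lemma is the classical flux argument. Since $\gamma$ is only $C^2$, we handle the commutator by factoring a divided difference, as in the theory of operator Lipschitz functions \cite{Pe}.

\begin{lem}\label{lem:trace}
For each $A\ge1$ there is a dyadic number $\varepsilon(A)\le1$, depending also on $d$ and $\Lambda$, with the following property. If $\gamma$ is normalized, $f$ is supported in $\tau=[-\varepsilon(A),\varepsilon(A))^d$, and $g:\R^d\to\R$ is $A$-Lipschitz, then
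\[
\int_{\R^d}|Ef(x,g(x))|^2\,dx\le2(2\pi)^d\|f\|_2^2 .
\]
\end{lem}

\begin{proof}
Write $\varepsilon=\varepsilon(A)$. For $\xi\ne\eta$ in $\tau$ we have $\gamma(\eta)-\gamma(\xi)=m(\xi,\eta)\cdot(\eta-\xi)$, where
\[
m(\xi,\eta)=\nabla\gamma(\xi)+r(\xi,\eta)\frac{\eta-\xi}{|\eta-\xi|^2},\qquad
r(\xi,\eta)=\gamma(\eta)-\gamma(\xi)-\nabla\gamma(\xi)\cdot(\eta-\xi).
\]
We claim that each component of $m$ has an expansion $m_j=\sum_\nu a_{j\nu}(\xi)\overline{a'_{j\nu}(\eta)}$, with $\sum_\nu|a_{j\nu}(\xi)a'_{j\nu}(\eta)|$ bounded and
\begin{equation}\label{eq:schur}
\sum_\nu\|a_{j\nu}f\|_2\|a'_{j\nu}f\|_2\lesssim\varepsilon\|f\|_2^2 .
\end{equation}
The term $\nabla\gamma(\xi)$ is $O(\varepsilon)$ and already has this form. Now take a pair $\theta\sim\theta'$ in $\tau$ of side $\delta\le\varepsilon$. Subtracting from $\gamma$ its affine Taylor polynomial at $\xi_\theta$ does not change $r$. Writing also $\eta-\xi=(\eta-\xi_\theta)-(\xi-\xi_\theta)$, we see that on $\theta\times\theta'$ the function $r$ is a sum of $d+2$ products $a(\xi)a'(\eta)$ with $\|a\|_\infty\|a'\|_\infty\lesssim\delta^2$. On the same set, $(\eta_j-\xi_j)/|\eta-\xi|^2$ agrees with a Fourier series whose coefficients have $\ell^1$ norm $O(1/\delta)$. So this pair contributes $O(\delta\|f_\theta\|_2\|f_{\theta'}\|_2)$ to \eqref{eq:schur}. Summing over pairs, and then over dyadic $\delta\le\varepsilon$, proves the claim.

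It suffices to bound the integral over an arbitrary closed ball $B\subset\R^d$. Replacing $g$ by $\max\{g,\min_Bg+\dist(\cdot,B)\}$, we may assume that $g(x)\to+\infty$ as $|x|\to\infty$. Let $\beta:\R\to[0,1]$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For $T>1+\max_Bg$, put
\[
b(x,t)=\one_{t\le T}\,\beta(t-g(x)),\qquad W(x,t)=\one_{t\le T}\,\beta'(t-g(x)).
\]
Both functions are bounded and compactly supported, so $N_\tau(W)<\infty$. As distributions,
\[
\partial_tb=W-\beta(T-g(x))\,\delta_{t=T},\qquad \partial_{x_j}b=-W\,\partial_jg .
\]
At $\zeta=\Gamma(\eta)-\Gamma(\xi)$ we have $\widehat{\partial_tb}(\zeta)=\sum_jm_j(\xi,\eta)\widehat{\partial_{x_j}b}(\zeta)$. Hence, by \eqref{eq:B},
\[
B_W(f,f)=\int\beta(T-g(x))|Ef(x,T)|^2dx+\sum_{j,\nu}B_{\partial_{x_j}b}(a_{j\nu}f,a'_{j\nu}f).
\]
Plancherel's theorem, \eqref{eq:CS} and \eqref{eq:schur} give $N_\tau(W)\le(2\pi)^d+CA\varepsilon N_\tau(W)$. If $CA\varepsilon\le1/2$, then $N_\tau(W)\le2(2\pi)^d$, uniformly in $\beta$. Since $Ef$ is continuous, we conclude by letting $\beta'$ tend to the Dirac mass at $0$.
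\end{proof}

\subsection{Proof of Theorem \ref{thm:bilinear}}

Rescale by $s$ at $\xi_{\theta_1}$ and multiply $w$ by a constant. We may then assume that $\gamma$ is normalized, that $\theta_1,\theta_2\subset[-4,4]^d$ are unit cubes at distance at least $1$, and that $K_{\theta_1}(w)=1$. The function $w_1=\phi*w$ is Lipschitz and compactly supported, and $\|w_1\|_\infty\lesssim1$.

We will choose small constants $\alpha_0$, $\alpha$ and $\varepsilon$ in this order, each depending only on $d$ and $\Lambda$. Split $\theta_1$ and $\theta_2$ into cubes of side $\varepsilon$. It is enough to treat $f_i$ supported in one such cube $\tau_i\subset\theta_i$, with center $\xi_i$.

\medskip\noindent\emph{Step 1: transversality.} Put
\[
\zeta_0=\Gamma(\xi_2)-\Gamma(\xi_1),\qquad \omega=\zeta_0/|\zeta_0|,\qquad v_i=(-\nabla\gamma(\xi_i),1).
\]
By \eqref{eq:convex},
\[
\zeta_0\cdot v_1=\gamma(\xi_2)-\gamma(\xi_1)-\nabla\gamma(\xi_1)\cdot(\xi_2-\xi_1)\ge\frac1{2\Lambda},
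\]
and in the same way $\zeta_0\cdot v_2\le-1/(2\Lambda)$. Since $|\zeta_0|\sim1$ and $|v_i|\sim1$, there is $c_0=c_0(d,\Lambda)>0$ such that
\begin{equation}\label{eq:transversal}
|\omega\cdot v_i|\ge c_0|v_i|,\qquad i=1,2 .
\end{equation}
Set $\alpha_0=c_0/(2M)$, with $M$ from Lemma \ref{lem:paths}. We write $\zeta'$ for the projection of $\zeta$ to $\omega^\perp$, and $\nabla'$ for the corresponding part of the gradient.

\medskip\noindent\emph{Step 2: definable averages.} We need a semialgebraic kernel whose spectrum lies in a narrow cone around $\omega$. Let $u_1,\dots,u_n$ be the vertices of a regular simplex inscribed in the unit sphere of $\omega^\perp$. The vectors $\omega_j=\omega+\alpha u_j$ form a basis of $\R^n$. Define
\[
\kappa(z)=|\det(\omega_1,\dots,\omega_n)|\prod_{j=1}^n(1-i\omega_j\cdot z)^{-2}.
\]
Then $\|\kappa\|_1=\pi^n$. Write $\zeta=\sum_j\lambda_j(\zeta)\omega_j$, so that $\omega\cdot\zeta=\sum_j\lambda_j(\zeta)$. From $(1-iy)^{-2}=\int_0^\infty\lambda e^{-\lambda+i\lambda y}d\lambda$ we get
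\begin{equation}\label{eq:kappa}
\widehat\kappa(\zeta)=(2\pi)^ne^{-\omega\cdot\zeta}\prod_{j=1}^n\lambda_j(\zeta)_+ .
\end{equation}
In particular, $\widehat\kappa$ is supported where $|\zeta'|\le\alpha\,\omega\cdot\zeta$. For $r>0$ put
\[
G_r=\kappa_r*w_1,\qquad\kappa_r=r^{-n}\kappa(\cdot/r).
\]
These functions are smooth, and $\|G_r\|_\infty\lesssim1$. The real and imaginary parts of $G_r=\kappa_r*\phi*w$ are integrals of semialgebraic functions. By (T1) and (T2) they belong to finitely many definable families, depending only on $d$ and $k$. Here the coefficients describing $w$, and the quantities $R_0$, $r$, $\omega_j$, all serve as parameters.

Fix $i\in\{1,2\}$ and abbreviate $N_{\tau_i}$ to $N$. We will show that
\begin{equation}\label{eq:goal}
\mathcal N:=\sup_{r>0}N(\partial_\omega G_r)\lesssim1 .
\end{equation}
By \eqref{eq:N} we already know that $\mathcal N\le\pi^nN(\partial_\omega w_1)<\infty$.

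\medskip\noindent\emph{Step 3: level sets.} Let $F$ be the real or the imaginary part of $G_r$, and let
\[
\Omega=\{z:|\nabla'F(z)|<\alpha_0|\partial_\omega F(z)|\}.
\]
The sets $\Omega\cap\{F=\lambda\}$ belong to finitely many definable families. By (T3), each is a union of $O(1)$ cells. Let $p,q$ lie in one cell, and let $c$ be the path given by Lemma \ref{lem:paths}. Along $c$ we have $\nabla F\cdot\dot c=0$, and hence $|\omega\cdot\dot c|\le\alpha_0|\dot c|$. Integrating gives
\[
|\omega\cdot(p-q)|\le M\alpha_0|p-q|=\tfrac12c_0|p-q| .
\]
By \eqref{eq:transversal}, the angle between $p-q$ and the line $\R v_i$ is at least $c_0/2$.

Rescaling by $1$ at $\xi_i$ is a shear of bounded distortion that makes $v_i$ vertical. It therefore maps the cell into the graph of an $A$-Lipschitz function, with $A=A(d,\Lambda)$. Require $\varepsilon\le\varepsilon(A)$. For $f$ supported in $\tau_i$, Lemma \ref{lem:trace} and the coarea formula give
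\[
\int_\Omega|\nabla F|\,|Ef|^2
=\int_{|\lambda|\le\|F\|_\infty}\int_{\Omega\cap\{F=\lambda\}}|Ef|^2\,d\cH^d\,d\lambda
\lesssim\|f\|_2^2 .
\]
Outside $\Omega$ we have $|\partial_\omega F|\le\alpha_0^{-1}|\nabla'G_r|$. Adding the real and imaginary parts, we obtain
\begin{equation}\label{eq:sheets}
N(\partial_\omega G_r)\le C+2\alpha_0^{-1}N(|\nabla'G_r|).
\end{equation}

\medskip\noindent\emph{Step 4: absorbing the last term.} Fix $\chi\in C_c^\infty(\omega^\perp)$, radial and equal to $1$ on the unit ball. Fix $\psi\in C_c^\infty((1,2))$ with $\int\psi(\rho)\,d\rho/\rho=1$. For a unit vector $u\perp\omega$, define $h_{r,\rho}$ by
\[
\widehat{h_{r,\rho}}(\zeta)=\frac{u\cdot\zeta}{\omega\cdot\zeta}\,
\chi\Big(\frac{\zeta'}{\alpha\,\omega\cdot\zeta}\Big)\,\psi(\rho\,\omega\cdot\zeta)\,
\Big(\frac r\rho\Big)^ne^{-(r-\rho)\omega\cdot\zeta}.
\]
In the variables $\rho\zeta'/\alpha$ and $\rho\,\omega\cdot\zeta$, this function is supported in a fixed compact set. Its derivatives of order at most $n+1$ in these variables are $O_d(\alpha q^n(1+q)^{n+1}e^{-q})$, where $q=r/\rho$. The same bound follows for $\|h_{r,\rho}\|_1$. Therefore $\int_0^\infty\|h_{r,\rho}\|_1\,d\rho/\rho\lesssim_d\alpha$.

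By \eqref{eq:kappa}, $\widehat\kappa(r\zeta)=(r/\rho)^ne^{-(r-\rho)\omega\cdot\zeta}\,\widehat\kappa(\rho\zeta)$. Comparing Fourier transforms, we find
\[
\partial_uG_r=\int_0^\infty h_{r,\rho}*\partial_\omega G_\rho\,\frac{d\rho}\rho .
\]
The integral converges in $L^1$, because $\|\partial_\omega G_\rho\|_1\le\pi^n\|\nabla w_1\|_1$. Now \eqref{eq:N} gives $N(|\nabla'G_r|)\le C_d\,\alpha\,\mathcal N$. Choose $\alpha\le\alpha_0/(4C_d)$. Then \eqref{eq:sheets} yields $\mathcal N\le C+\mathcal N/2$, which proves \eqref{eq:goal}.

\medskip\noindent\emph{Step 5: conclusion.} Let $H=\partial_\omega G_1$, so that $\widehat H=i(\omega\cdot\zeta)\,\widehat\kappa\,\widehat{w_1}$. We have $\lambda_j(\zeta_0)=|\zeta_0|/n$ for every $j$. Hence, on a ball $B(\zeta_0,2c_1)$ with $c_1=c_1(d,\Lambda)>0$, the function $(\omega\cdot\zeta)\widehat\kappa$ is smooth and bounded away from zero, with bounds depending only on $d$ and $\Lambda$. So there is $\mu'$ with $\|\mu'\|_1\lesssim1$ and $\widehat{w_1}=\widehat{\mu'}\,\widehat H$ on $B(\zeta_0,c_1)$.

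Take $\varepsilon$ so small that $\Gamma(\tau_2)-\Gamma(\tau_1)\subset B(\zeta_0,c_1)$. By \eqref{eq:B} and \eqref{eq:mollify},
\[
B_w(f_1,f_2)=B_{\mu*\mu'*H}(f_1,f_2).
\]
By \eqref{eq:N}, \eqref{eq:CS} and \eqref{eq:goal} for $i=1,2$, this is $O(\|f_1\|_2\|f_2\|_2)$. \qed

\section{Theorem \ref{thm:global}: Reduction to small cubes}\label{sec:reduction}

We first sum Theorem \ref{thm:bilinear} over Whitney pairs, down to a chosen scale.

\begin{prop}\label{prop:whitney}
Let $w\ge0$ be as in Theorem \ref{thm:bilinear}, let $f\in L^2$ have compact support, and let $S$ be dyadic. Then
\begin{equation}\label{eq:whitney}
\int w|Ef|^2\lesssim\sum_{\substack{s\le S\\ \text{dyadic}}}\ \sum_{\theta\in\cD_s}K_\theta(w)\|f_\theta\|_2^2+\sum_{\theta\in\cD_S}N_\theta(w)\|f_\theta\|_2^2 .
\end{equation}
If $f$ is supported in $[0,1)^d$ and $S\ge1$, the terms with $s<1$ may be omitted.
\end{prop}

\begin{proof}
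The space $\R^d\times\R^d$ is partitioned by the products $\theta\times\theta'$ with $\theta\sim\theta'$ and $s\le S$, together with the products of adjacent cubes in $\cD_S$. Expand $B_w(f,f)$ accordingly. Since $\sim$ is symmetric, Theorem \ref{thm:bilinear} bounds a term of the first kind by a constant times
$K_\theta(w)\|f_\theta\|_2^2+K_{\theta'}(w)\|f_{\theta'}\|_2^2$.
Terms of the second kind are bounded by \eqref{eq:CS}. Each cube occurs in $O(1)$ terms. Finally, no pair $\theta\sim\theta'$ with $s<1$ has both cubes meeting $[0,1)^d$.
\end{proof}

We turn to Theorem \ref{thm:global}. If $L(U)=0$, then $U$ is a null set. If $0<L(U)<\infty$, we rescale by $L(U)^{1/2}$. By a limiting argument, we may therefore assume that $U$ is bounded, that $L(U)\le1$, and that $f$ has compact support.

Let $U_t=\{x:(x,t)\in U\}$ and $\varrho(x,t)=\dist(x,\R^d\setminus U_t)$. Define
\[
V_0=\{\varrho>1\},\qquad V_j=\{8^{-j}<\varrho\le8^{1-j}\}\quad(j\ge1).
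\]
These sets cover the interior of $U$, which differs from $U$ by a null set. By (T1) their complexity is $O(1)$, uniformly in $j$. It thus suffices to prove
\begin{equation}\label{eq:layer}
\int_{V_j}|Ef|^2\lesssim4^{-j}\|f\|_2^2 .
\end{equation}

Let $\varepsilon_0=\varepsilon(1)$ be given by Lemma \ref{lem:trace}, and put $S_j=2^j/\varepsilon_0$. We claim that
\begin{equation}\label{eq:thin}
|(V_j)_t\cap B(x,s)|\lesssim8^{-j}s^{d-1}\qquad\text{for all }x,t\text{ and }0<s\le S_j .
\end{equation}
This is trivial for $j=0$. For $j\ge1$, the slice $(V_j)_t$ lies within distance $8^{1-j}$ of $\partial U_t$. This boundary lies in the zero set of a nonzero polynomial of degree at most $k^2$, namely the product of those defining polynomials that do not vanish identically at time $t$. By Wongkew's theorem \cite{Wo}, the $h$-neighborhood of such a zero set meets a ball of radius $s$ in measure $O(hs^{d-1})$. This proves \eqref{eq:thin}.

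Integrating \eqref{eq:thin} in $t$ gives $K_\theta(\one_{V_j})\lesssim8^{-j}s$ for $\theta\in\cD_s$ and $s\le S_j$. Apply \eqref{eq:whitney} with $w=\one_{V_j}$ and $S=S_j$. The first sum is geometric, and is bounded by a constant times
\[
8^{-j}S_j\|f\|_2^2\lesssim4^{-j}\|f\|_2^2 .
\]
So \eqref{eq:layer} reduces to the following statement.

\begin{prop}\label{prop:small}
For every $\theta\in\cD_{S_j}$, we have $N_\theta(\one_{V_j})\lesssim4^{-j}$.
\end{prop}

\section{Theorem \ref{thm:global}: The case of small cubes}

In this section we prove Proposition \ref{prop:small}. The plan is to show that, after rescaling, $V_j$ lies within bounded distance of $O(1)$ Lipschitz graphs, and then to use Lemma \ref{lem:trace}.

Put $s=2^j$ and rescale by $s$ at $\xi_\theta$. Then $\gamma$ becomes normalized, and $\theta$ becomes a cube $\tau\subset[-\varepsilon_0,\varepsilon_0)^d$. The images $\tilde U$ and $\tilde V$ of $U$ and $V_j$ have three properties:
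\begin{itemize}
\item[(i)] $L(\tilde U)\le s^{-2}$;
\item[(ii)] if $(x,t)\in\tilde V$ and $|y-x|\le s^{-4}$, then $(y,t)\in\tilde U$;
\item[(iii)] every slice $\tilde V_t$ meets every unit ball in measure $O(s^{-4})$.
\end{itemize}
Here (ii) holds because $\varrho>s^{-3}$ on $V_j$, and (iii) is \eqref{eq:thin}. Since $N_\theta(\one_{V_j})=s^2N_\tau(\one_{\tilde V})$, we must show that
\begin{equation}\label{eq:last}
N_\tau(\one_{\tilde V})\lesssim s^{-4}.
\end{equation}
By (T1) and (T3), the set $\tilde V$ is a union of $O(1)$ cells. Fix one of them, and call it $Z$.

\subsection{The geometry of a cell}

\begin{lem}\label{l:cell}
There is $D\lesssim1$ such that $|t_p-t_q|\le|x_p-x_q|+D$ for all points $p=(x_p,t_p)$ and $q=(x_q,t_q)$ of $Z$.
\end{lem}

\begin{proof}
Suppose that $T=t_q-t_p>|x_p-x_q|$. We show that $T\lesssim1$. Lemma \ref{lem:paths} gives a path $(x(u),t(u))$ in $Z$ from $p$ to $q$, of length at most $2MT$. Let $J$ be the set of $u$ near which the path is $C^1$ and at which $|\dot x|<4M\dot t$. Off $J$ we have $\dot t\le|\dot x|/(4M)$ almost everywhere. So the complement of $J$ contributes at most $T/2$ to $\int\dot t=T$, and $\int_J\dot t\ge T/2$.

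The paths form a definable family. By (T1), the set $J$ splits into $O(1)$ points and intervals, such that every component of $\dot x/\dot t$ is monotone on each interval. One of these intervals gives a $C^1$ curve $(X(t),t)\in Z$, defined for $t$ in an open interval $I$ with $|I|\gtrsim T$. It satisfies $|X'|\le4M$, and the components of $X'$ are monotone. In particular, $X'$ has total variation at most $8Md$.

Let $m=\lfloor s^2|I|/2\rfloor$, and suppose that $m\ge8Mds^2$. The interval $I$ contains $m$ disjoint open intervals of length $2s^{-2}$. On one of them, $X'$ varies by at most $8Md/m\le s^{-2}$. Over that interval, the tangent line at the midpoint stays within $s^{-4}$ of $X(t)$. By (ii) this line spends time at least $2s^{-2}$ in $\tilde U$, which contradicts (i).

Hence $m<8Mds^2$. Since $s\ge1$, we get $|I|<2(m+1)s^{-2}\le16Md+2$, and so $T\lesssim1$.
\end{proof}

\subsection{Estimating the mass on a cell}

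The function
\[
g(x)=\inf_{p\in Z}\big(t_p+|x-x_p|\big)
\]
is $1$-Lipschitz. By Lemma \ref{l:cell}, every $q\in Z$ satisfies $t_q-D\le g(x_q)\le t_q$. The mollifier $\phi$ is bounded and supported in the unit ball, so (iii) gives
\[
\phi*\one_Z\lesssim s^{-4}\,\one_{\{|t-g(x)|\le D+2\}} .
\]
Apply Lemma \ref{lem:trace} to the graphs of $g+a$, and integrate over $|a|\le D+2$. This gives $N_\tau(\phi*\one_Z)\lesssim s^{-4}$. By \eqref{eq:mollify}, the same bound holds for $N_\tau(\one_Z)$. Summing over the cells proves \eqref{eq:last}. This completes the proofs of Proposition \ref{prop:small} and Theorem \ref{thm:global}. \qed

\section{Proofs of Theorem \ref{thm:main} and the corollaries}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By compactness, we may assume that $f$ is supported in a small neighborhood of one point of $\Sigma$. After an orthogonal change of coordinates, the hypersurface is there the graph of a $C^2$ function $\gamma_0$ defined near a point $\xi_0$, with $\nabla^2\gamma_0(\xi_0)$ positive definite. Let $P$ be the quadratic Taylor polynomial of $\gamma_0$ at $\xi_0$. Let $\chi\in C_c^\infty$ equal $1$ near the origin, and put
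\[
\gamma=P+\chi\big((\cdot-\xi_0)/\delta\big)(\gamma_0-P).
\]
The Hessian of the last term tends to zero uniformly as $\delta\to0$. For small $\delta$, therefore, $\gamma$ satisfies \eqref{eq:convex} for some $\Lambda$ and agrees with $\gamma_0$ near $\xi_0$.

Now $\widehat{f\,d\sigma}(z)=Ef_0(-z)$, where $\|f_0\|_2\lesssim_\Sigma\|f\|_{L^2(\sigma)}$. Since $L(-U)\le\sup_\ell\cH^1(U\cap\ell)$, the result follows from Theorem \ref{thm:global}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stein}]
Replacing $w$ by $\min\{w,m\}\one_{B(0,m)}$ keeps the complexity $O(1)$. By monotone convergence, we may assume that $w$ is bounded and compactly supported. Choose a dyadic $S$ with $R\le S^2<4R$.

Let $\theta\in\cD_S$. After rescaling by $S$ at $\xi_\theta$, the weight vanishes for $|t|>1$, so its convolution with $\phi$ vanishes for $|t|>2$. Thus \eqref{eq:mollify} and \eqref{eq:N} give $N_\theta(w)\lesssim K_\theta(w)$. Proposition \ref{prop:whitney} now yields
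\begin{equation}\label{eq:scales}
\int w|Ef|^2\lesssim\sum_{\substack{1\le s\le S\\ \text{dyadic}}}\ \sum_{\theta\in\cD_s}K_\theta(w)\|f_\theta\|_2^2 .
\end{equation}
There are $O(\log R)$ values of $s$, which proves the upper bound in \eqref{eq:knapp}.

Let $\xi\in\theta\in\cD_s$. Every $\theta$-tube is covered by lines $\{(x_0-t\nabla\gamma(\xi),t)\}$ with $x_0$ in a ball of radius $O(s)$. By Fubini's theorem, $K_\theta(w)\lesssim X^*w(\xi)$. Inserting this into \eqref{eq:scales} proves \eqref{eq:stein}.

For the lower bound in \eqref{eq:knapp}, let $T$ be a $\theta$-tube centered at $z_0$. Take $f=e^{-iz_0\cdot\Gamma}\one_{c\theta}$, where $c=c(d,\Lambda)$ is small. Then $|Ef|\gtrsim s^{-d}$ on $T$ and $\|f\|_2^2\sim s^{-d}$. Hence $N_Q(w)\gtrsim s^{-d}\int_Tw$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smoothing}]
Let $\sigma$ be surface measure on $S^{n-1}$, and let $f_r(\omega)=\widehat f(r\omega)$. Polar coordinates and Plancherel's theorem in $t$ give, for Schwartz $f$,
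\[
\int_\R\big||D|^{1/2}e^{it\Delta}f(y)\big|^2dt=c_n\int_0^\infty r^{2n-2}\,|\widehat{f_r\,d\sigma}(-ry)|^2\,dr .
\]
Integrate over $y\in U$, and apply Theorem \ref{thm:main} to the set $-rU$. The result is bounded by a constant times
\[
\sup_\ell\cH^1(U\cap\ell)\int_0^\infty r^{n-1}\|f_r\|_{L^2(\sigma)}^2\,dr .
\]
The last integral equals $(2\pi)^n\|f\|_2^2$. The general case follows by density.
\end{proof}

\end{document}
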